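# Ellipsoids stochastically maximize the number of vertices of a random polytope

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the distribution of the number of vertices of the convex hull of $n$ uniform random points in a convex body $K\subset\mathbb R^d$. We prove that it is stochastically largest when $K$ is an ellipsoid, for every $n$ and every $d$, and that equality at a single nontrivial threshold characterizes ellipsoids. The inequality holds jointly with the missed volume, and also in the Poisson model. No regularity of $\partial K$ is needed. The main step is a log-concavity theorem for tail probabilities, proved by exploring the sample from the boundary inwards.

## 1. Introduction

Let $K\subset\mathbb R^d$, $d\ge2$, be a convex body, and let $P_{K,n}$ be the convex hull of $n$ independent uniform points of $K$. We write $N=N(P_{K,n})$ for its number of vertices and $A=A(P_{K,n})$ for the volume of $K\setminus P_{K,n}$. Throughout, $B$ is a Euclidean ball with $\operatorname{Vol}B=\operatorname{Vol}K$. Our main result compares the distributions for $K$ and for $B$.

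**Theorem 1.1.** *For all integers $n\ge1$, $k\ge0$ and all real $a\geq 0$,*
$$
P\big(N(P_{K,n})\ge k,\ A(P_{K,n})\ge a\big)\ \le\ P\big(N(P_{B,n})\ge k,\ A(P_{B,n})\ge a\big).\tag{1.1}
$$

Taking $a=0$, we see that $N(P_{B,n})$ stochastically dominates $N(P_{K,n})$. Thus ellipsoids maximize every quantile of $N$, and $\mathbb E\,\varphi(N)$ for every increasing $\varphi$. For $d=3$ the same holds for the numbers of edges and facets, which equal $3N-6$ and $2N-4$ almost surely when $n\ge4$. We also determine the cases of equality.

**Theorem 1.2.** *Let $d+2\le k\le n$. Then $P(N(P_{K,n})\ge k)=P(N(P_{B,n})\ge k)$ if and only if $K$ is an ellipsoid.*

For other $k$ the probability does not depend on $K$.

The problem goes back to Sylvester's four point problem, which is the case $d=2$, $k=n=4$, solved by Blaschke [2]. Groemer [7, 8] showed that ellipsoids minimize the moments of $\operatorname{Vol}P_{K,n}$. Through the identities of Efron [6] and Buchta [4], this gives the extremal property for $\mathbb E[N]$, for the factorial moments of $n-N$, and for the lowest threshold $k=d+2$. Paouris and Pivovarov [10] proved the stochastic inequality for $A$ alone, which is the case $k=0$ of (1.1). Marckert and Rahmani [9] settled $d=2$, $k=n=5$, and conjectured the planar case $k=n$ in general. Bárány's limit theorem [1] gives that case to exponential order.

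The difficulty in passing to the whole distribution is that $N$, unlike the volume, is not convex under the motions used in Steiner symmetrization. Moreover, for intermediate $k$ the probability $P(N\ge k)$ is an alternating sum of Groemer's moments, so his inequalities give it no sign. We show that, after a suitable conditioning, this probability is log-concave along those motions.

We do not treat minimizers, or faces of positive dimension when $d\ge4$.

### 1.1. The Poisson model

Let $\Pi_K$ be the convex hull of a Poisson process of unit intensity in $K$. The number of points has the same law for $K$ and $B$, and conditioning on it gives the following.

**Corollary 1.3.** *Inequality (1.1) holds with $\Pi_K,\Pi_B$ in place of $P_{K,n},P_{B,n}$. For $a=0$ and any $k\ge d+2$, equality holds if and only if $K$ is an ellipsoid.*

In the plane, Pardon [11] proved central limit theorems for $N(\Pi_K)$ and $A(\Pi_K)$ which are uniform over all $K$; see Thäle [15] for the optimal rate. The range of possible means is bounded above there by means of Groemer's inequality. Corollary 1.3 is the exact distributional form of that bound. For instance, if $\mu_v$ and $\sigma_v^2$ are the mean and variance of $N(\Pi_B)$ for a disc of area $v$, then it combines with [11] to give
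$$
\lim_{v\to\infty}\ \sup_{\operatorname{Area}K=v}P\big(N(\Pi_K)\ge\mu_v+x\sigma_v\big)=\frac1{\sqrt{2\pi}}\int_x^\infty e^{-s^2/2}\,ds .
$$

## 2. The basic decomposition

Fix a direction, which we call vertical. Write points as $(x,y)\in\mathbb R^{d-1}\times\mathbb R$, with *abscissa* $x$ and *height* $y$. Let $K'$ be the projection of $K$ to $\mathbb R^{d-1}$. The chord of $K$ over $x\in K'$ has length $\ell(x)$ and midpoint at height $m(x)$. For $|t|\le1$ put
$$
K_t=\{(x,y):x\in K',\ |y-tm(x)|\le \ell(x)/2\}.
$$
These are convex bodies of equal volume. We have $K_1=K$, the body $K_0$ is its Steiner symmetral, and $K_{-t}$ is the reflection of $K_t$.

Assume $n\ge d+1$, since otherwise $N=n$ and $A=\operatorname{Vol}K$ almost surely. The *silhouette* of the sample consists of the points whose abscissas are vertices of the convex hull of all the abscissas. Almost surely these points are vertices of the random polytope.

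Let $S=(s_1,\dots,s_q)$ be points of $\operatorname{int}K'$ which are the vertices of a $(d-1)$-dimensional polytope $D$. For $p\in\mathbb R^q$ let $P(p)=\operatorname{conv}\{(s_1,p_1),\dots,(s_q,p_q)\}$. Given a bounded weight $\psi\ge0$, define
$$
G_S(t,p)=\int_{(K_t\cap(D\times\mathbb R))^{n-q}}\mathbf 1\{q+c\ge k\}\;\psi\big(\operatorname{Vol}\operatorname{conv}(P(p),z_1,\dots,z_{n-q})\big)\,dz .
$$
Here $c$ is the number of points $z_r$ lying outside the convex hull of $P(p)$ and the other $z$'s. The function $G_S$ is defined on the convex set
$$
\{(t,p):|t|\le1,\ |p_r-tm(s_r)|\le\ell(s_r)/2\text{ for all }r\},
$$
and we extend it by zero. Put $\Psi_S(t)=\int G_S(t,p)\,dp$. Splitting according to the silhouette gives
$$
\mathbb E\big[\mathbf 1\{N\ge k\}\,\psi(\operatorname{Vol}P_{K_t,n})\big]=(\operatorname{Vol}K)^{-n}\sum_{q=d}^n\binom nq\int\Psi_S(t)\,dS.\tag{2.1}
$$

Everything rests on the following statement.

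**Proposition 2.1.** *If $\psi(v)=\mathbf 1\{v\le v_0\}$ with $v_0\le\infty$, then $G_S$ is log-concave.*

We prove it in a model with finitely many abscissas, in which some boundary points may be *pinned*, meaning that they are always included in the convex hull.

- In Section 3 we show that the derivatives of the relevant integral are integrals of the same kind, with one more pinned point and one fewer random point (Lemma 3.4).
- In Section 4 we prove log-concavity up to a third-order error when the body is close to the hull of the pinned points (Proposition 4.1).
- In Section 5 we carry this estimate to every body, by induction on the number of random points (Theorem 5.1).

Sections 6 and 7 deduce Theorems 1.1 and 1.2.

Conditioning on the extreme abscissas and pinning a boundary point both appear, in the plane, in [9]. Deducing concavity of a function from concavity of its derivatives is the scheme of the Bochner-type arguments in [14] and [3]. The matching of speeds in Section 5 is modelled on the Kneser–Süss proof of the Brunn–Minkowski inequality (see [13]).

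## 3. Notation and definitions

In Sections 3–5, $S$ and $D$ are fixed, and $n$ denotes the number of random points outside the silhouette. The weight $\psi:\mathbb R\to(0,\infty)$ is smooth, with
$$
(\log\psi)'<0,\qquad(\log\psi)''\le0.\tag{3.1}
$$

**Definition 3.1.** Let $Y\subset D\times\mathbb R$ be a finite set containing a point over each vertex of $D$, or the convex hull of such a set. For $x\in D$, let $[L_x(Y),U_x(Y)]$ be the section of $\operatorname{conv}Y$ over $x$. For a finite measure $\nu$ on $D$ put
$$
W_\nu^+(Y)=\int U_x(Y)\,d\nu(x),\qquad W_\nu^-(Y)=-\int L_x(Y)\,d\nu(x),\qquad W_\nu=W_\nu^++W_\nu^-.
$$

For Lebesgue measure, $W_{\rm Leb}$ is the volume of $\operatorname{conv}Y$. The number $U_x(Y)$ is the largest height of a convex combination of points of $Y$ with abscissa $x$. This gives two facts.

**(a)** For fixed abscissas, $U_x$ and $-L_x$ are maxima of finitely many linear functions of the heights. They are convex and $1$-Lipschitz in the supremum norm.

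**(b)** Adding a point $(x,y)$ with $y\le U_x(Y)$ does not change the upper envelope $U$. Adding a point with $y\ge L_x(Y)$ does not change the lower envelope $L$.

Fix a finite set $X\subset\operatorname{int}D$ of *sites* and weights $\lambda_x>0$. Put $\lambda=\sum\lambda_x\delta_x$ and $\Lambda=\sum\lambda_x$. Let $I=X\times\{+,-\}$, and write $\lambda_i=\lambda_x$ for $i=(x,\pm)$. A vector $h=(p,(h_i)_{i\in I})\in\mathbb R^q\times\mathbb R^I$ specifies the *silhouette points* $(s_r,p_r)$, the *top points* $z_{x,+}(h)=(x,h_{x,+})$ and the *bottom points* $z_{x,-}(h)=(x,-h_{x,-})$.

**Definition 3.2.** Let $\Omega$ be the set of $h$ such that each top point lies strictly above the upper envelope of the silhouette points and the other top points, and each bottom point lies strictly below the lower envelope of the silhouette points and the other bottom points.

By (a), $\Omega$ is open and convex. It is nonempty: take $p=0$ and $h_{x,\pm}=C-|x|^2$ with $C$ large. Its closure $\overline\Omega$ is therefore given by the weak inequalities.

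If $h\in\overline\Omega$, then by (b) the convex hull $K_h$ of all these points has section exactly $[-h_{x,-},h_{x,+}]$ over each site $x$. Conversely, $h\in\overline\Omega$ whenever some convex set containing the silhouette points has these sections.

For $J\subset I$, let $P_J(h)$ be the convex hull of the silhouette points and the *pinned points* $z_i(h)$, $i\in J$. Put
$$
g_{x,+}(h)=U_x(P_J(h)),\qquad g_{x,-}(h)=-L_x(P_J(h)),\qquad W_\nu(h)=W_\nu(P_J(h)).
$$
These are convex functions of $h$ depending only on $p$ and $(h_i)_{i\in J}$. On $\overline\Omega$ we have $g_i\le h_i$, with equality for $i\in J$.

Fix $\eta>0$. Let $\mu_h$ be the measure which is $\lambda_x\,dy$ on each segment $\{x\}\times[-h_{x,-},h_{x,+}]$, together with two extra atoms of mass $\eta$. We call the atoms the *counted ghost* and the *uncounted ghost*, and all other points *real*. The ghosts serve to keep our integrals positive, and will be removed at the end.

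**Definition 3.3.** The *score* $c$ of an $n$-tuple is the number of its entries which are counted ghosts, plus the number of its real entries which lie outside the convex hull of $P_J(h)$ and the other real entries. For integers $n\ge0$ and $j\le n$, and $h\in\overline\Omega$, put
$$
Z_{J,n,j}(h)=\int\mathbf 1\{c\ge j\}\;\psi\big(\operatorname{Vol}\operatorname{conv}(P_J(h),\text{real entries})\big)\,d\mu_h^{\otimes n}.
$$

**Lemma 3.4.** *The function $Z_{J,n,j}$ is positive, and Lipschitz on bounded subsets of $\overline\Omega$. If $n\ge1$ and $i\notin J$, then on $\Omega$*
$$
\frac{\partial Z_{J,n,j}}{\partial h_i}=n\lambda_i\,Z_{J\cup\{i\},\,n-1,\,j-1}.\tag{3.2}
$$

*Proof.* The tuple consisting of counted ghosts has score $n\ge j$, which gives positivity.

Fix the site or ghost type of each entry. By (a), the score depends only on the signs of finitely many linear forms in the heights and $h$. In each form, the height of the entry being tested has coefficient $1$. Changing $h$ by $\delta$ therefore changes the score on a set of measure $O(\delta)$. It also changes the limits of integration and the weight by $O(\delta)$. This proves the Lipschitz bound.

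For $i\notin J$, the coordinate $h_i$ occurs only as a limit of integration. Increase it by $\delta$. Tuples with two or more entries in the new interval have measure $O(\delta^2)$. A single entry in the new interval lies outside $K_h$, which contains $P_J(h)$ and all the other real entries. It therefore contributes $1$ to the score, and it acts on the other entries as a pinned point. Moving it to $z_i(h)$ changes the integral over the other entries by $O(\delta)$, as above. This proves (3.2) for the right derivative. That derivative is continuous, so (3.2) follows. ∎

## 4. A boundary estimate

Fix $J$, $n\ge1$ and $j\le n$, and write $Z=Z_{J,n,j}$. Call $h^0\in\overline\Omega$ *flat* if $h^0_i=g_i(h^0)$ for all $i\in I$.

**Proposition 4.1.** *Let $h^0$ be flat. There is a constant $C$ such that, for all sufficiently small $\delta$ and all $a,b\in\overline\Omega$ within distance $\delta$ of $h^0$,*
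$$
\sqrt{Z(a)Z(b)}\le Z\Big(\frac{a+b}2\Big)+C\delta^3 .
$$

Call a real point *outer* if it lies outside $P_J(h)$. The total mass of $\mu_h$, and the mass of the outer points together with the counted ghost, are
$$
M(h)=2\eta+\sum_i\lambda_ih_i,\qquad R(h)=M(h)-\eta-W_\lambda(h).
$$
Thus $M$ is affine, $R$ is concave, and $\eta\le R\le M-\eta$. If every outer entry contributed to the score, the tuples of score at least $j$ would have mass
$$
F(M,R)=\sum_{r\ge\max(j,0)}\binom nrR^r(M-R)^{n-r}.
$$

**Lemma 4.2.** *The function $F$ is log-concave on $\{0<R<M\}$. We have $\partial_RF>0$ if $j\ge1$, and $\partial_RF=0$ if $j\le0$.*

*Proof.* If $j\le0$, then $F=M^n$. Otherwise the beta integral for the binomial tail gives
$$
F(M,R)=n\binom{n-1}{j-1}\int_0^Rs^{j-1}(M-s)^{n-j}\,ds .
$$
The integrand is log-concave on the convex set $\{0<s<R<M\}$. By Prékopa's theorem [12], marginals of log-concave functions are log-concave. The sign of $\partial_RF$ is clear from the formula. ∎

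The interaction between outer points is measured by
$$
Q_\nu(h)=\int_{z\text{ outer}}\big[W_\nu(P_J(h)\cup\{z\})-W_\nu(P_J(h))\big]\,d\mu_h(z).
$$

**Lemma 4.3.** *Let $\varepsilon>0$. On the set of $h\in\overline\Omega$ with $\max_i(h_i-g_i(h))\le\varepsilon$, the function $Q_\nu+\varepsilon\Lambda W_\nu$ coincides with a convex function of $h$.*

*Proof.* By (b), the outer points above $P_J(h)$ contribute
$$
\sum_x\lambda_x\int_0^\varepsilon\Big[W^+_\nu\big(P_J(h)\cup\{(x,h_{x,+}-s)\}\big)-W^+_\nu(P_J(h))\Big]\,ds
$$
to $Q_\nu$. Indeed, such points do not change the lower envelope, and the integrand vanishes once $h_{x,+}-s\le g_{x,+}(h)$. After adding $\varepsilon\Lambda W^+_\nu(P_J(h))$, what remains is an integral of convex functions of $h$, by (a). The outer points below $P_J(h)$ are treated in the same way, using $W_\nu^-$. ∎

*Proof of Proposition 4.1.* Let $h\in\overline\Omega$ be within $\delta$ of $h^0$, and write $V=W_{\rm Leb}(h)$. By flatness and (a), we have $h_i-g_i(h)\le\varepsilon$ for all $i$, where $\varepsilon$ is a constant multiple of $\delta$. Hence the outer points have mass $O(\delta)$, and $Q_\nu=O(\delta^2)$.

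We expand $Z-\psi(V)F(M,R)$ according to the number of outer entries.

*No outer entry.* The contribution is zero.

*One outer entry.* This entry counts towards the score, and it increases the volume by $O(\delta)$. The contribution is
$$
\alpha_1\psi'(V)Q_{\rm Leb}+O(\delta^3),
$$
where $\alpha_1$ is $n$ times the mass of the $(n-1)$-tuples with no outer entry and at least $j-1$ counted ghosts.

*Two outer entries.* The weight is $\psi(V)+O(\delta)$. Both entries count unless one lies in the convex hull of $P_J(h)$ and the other. In that case exactly one counts, apart from the null set where they coincide. The ordered pairs $(z,z')$ of outer points with $z'\in\operatorname{conv}(P_J(h),z)$ have mass $Q_\lambda$, because this convex hull lies in $K_h$. The contribution is
$$
-\alpha_2\psi(V)Q_\lambda+O(\delta^3),
$$
where $\alpha_2$ is $n(n-1)$ times the mass of the $(n-2)$-tuples with no outer entry and exactly $j-2$ counted ghosts. In particular $\alpha_2=0$ if $j\le1$.

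*Three or more outer entries.* The contribution is $O(\delta^3)$.

The coefficients $\alpha_1,\alpha_2$ are nonnegative polynomials in $W_\lambda(h)$. Since $Q_\nu=O(\delta^2)$, we may evaluate all coefficients at $h^0$ at a cost of $O(\delta^3)$. Taking logarithms gives
$$
\log Z=\log F(M,R)+\log\psi(V)-\kappa Q_\lambda-\kappa'Q_{\rm Leb}+O(\delta^3),\tag{4.1}
$$
with constants $\kappa,\kappa'\ge0$, and $\kappa=0$ if $j\le 0$.

For a function $f$, write $[f]=f(\frac{a+b}2)-\frac12(f(a)+f(b))$, and put $\Delta_\nu=-[W_\nu]\ge0$. Then $[M]=0$, $[R]=\Delta_\lambda$ and $[V]=-\Delta_{\rm Leb}$. Lemma 4.2 and (3.1) give
$$
[\log F(M,R)]\ge\theta\Delta_\lambda,\qquad[\log\psi(V)]\ge\theta'\Delta_{\rm Leb}.
$$
Here $\theta'>0$ and $\theta\geq 0$ are lower bounds for $-(\log\psi)'$ and $\partial_R\log F$ near the values at $h^0$, and $\theta>0$ if $j\ge1$. Lemma 4.3 gives $[-Q_\nu]\ge-\varepsilon\Lambda\Delta_\nu$. Substituting in (4.1),
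$$
[\log Z]\ge(\theta-\kappa\varepsilon\Lambda)\Delta_\lambda+(\theta'-\kappa'\varepsilon\Lambda)\Delta_{\rm Leb}-O(\delta^3).
$$
For small $\delta$ both coefficients are nonnegative. Hence $[\log Z]\ge-O(\delta^3)$, as required. ∎

## 5. Log-concavity

**Theorem 5.1.** *For every $J\subset I$, $n\ge0$ and $j\le n$, the function $Z_{J,n,j}$ is log-concave on $\overline\Omega$.*

*Proof.* We use induction on $n$. For $n=0$ the function is $\psi(W_{\rm Leb}(h))$, which is log-concave by (a) and (3.1).

Let $n\ge1$ and write $Z=Z_{J,n,j}$. For $i\notin J$, let $Z_i$ be the right side of (3.2). Each $Z_i$ is positive, Lipschitz on bounded sets, and log-concave by induction.

Fix $h\in\Omega$ and a unit vector $\xi$. We will show that
$$
\sqrt{Z(h+t\xi)Z(h-t\xi)}\le Z(h)+O(t^3)\qquad(t\downarrow0).\tag{5.1}
$$
To do so, we shrink the two bodies $h\pm t\xi$ towards the hull of their pinned points. We choose the speeds so that, at each top or bottom point, the two values of $\log Z$ change at the same rate.

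*The path of midpoints.* Let $h^0$ have the same $p$ as $h$, and $h^0_i=g_i(h)$ for all $i$. It records the sections of the convex set $P_J(h)$, so $h^0\in\overline\Omega$. It is flat, because $P_J(h^0)=P_J(h)$. The vector $w=h-h^0$ is nonnegative and supported on $I\setminus J$. Put $\gamma(\tau)=h^0+\tau w$.

Choose $\rho>0$ so that the closed ball of radius $\rho$ about $h$ lies in $\Omega$. By convexity, the closed ball of radius $\rho\tau$ about $\gamma(\tau)$ lies in $\Omega$ for $0<\tau\le1$. On the union of these balls, the functions $r_i=Z_i/Z$ are Lipschitz and bounded away from zero.

*The two paths.* Write $a=\gamma+v$ and $b=\gamma-v$, where $v(\tau)$ solves
$$
\dot v_i=w_i\,\frac{r_i(b)-r_i(a)}{r_i(a)+r_i(b)}\quad(i\in I\setminus J),\qquad v(1)=t\xi,\tag{5.2}
$$
and the other coordinates of $v$ are constant. As long as $|v|\le\rho\tau$, the right side is Lipschitz in $v$ and satisfies $|\dot v|\le L|v|$, with $L$ independent of $t$. Solving backwards from $\tau=1$, Gronwall's inequality gives $|v|\le e^Lt$. So for small $t$ the solution exists on $[\tau_0,1]$, where $\tau_0=2e^Lt/\rho$, and both paths stay in $\Omega$.

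By (5.2), for $i\in I\setminus J$,
$$
\dot a_i,\dot b_i\ge0,\qquad\dot a_i+\dot b_i=2w_i,\qquad\dot a_i\,r_i(a)=\dot b_i\,r_i(b).
$$
Only these coordinates move, so (3.2) applies, and
$$
\begin{aligned}
\frac d{d\tau}\sqrt{Z(a)Z(b)}
&=\sqrt{Z(a)Z(b)}\,\sum_{i\notin J}\frac{\dot a_ir_i(a)+\dot b_ir_i(b)}2\\
&=\sum_{i\notin J}\sqrt{\dot a_i\dot b_i}\,\sqrt{Z_i(a)Z_i(b)}\\
&\le\sum_{i\notin J}w_i\,Z_i(\gamma)=\frac d{d\tau}Z(\gamma).
\end{aligned}
$$
The second equality holds because the two terms being averaged are equal. The inequality uses the arithmetic–geometric mean inequality and the log-concavity of $Z_i$.

Thus $\sqrt{Z(a)Z(b)}-Z(\gamma)$ is nonincreasing in $\tau$. At $\tau_0$, both $a$ and $b$ are within $O(t)$ of the flat point $h^0$. By Proposition 4.1 this difference is at most $O(t^3)$ at $\tau_0$, and hence also at $\tau=1$. This is (5.1).

*Conclusion.* Let $f$ be the restriction of $\log Z$ to a segment in $\Omega$. It is continuous, and by (5.1)
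$$
\limsup_{t\downarrow0}\frac{f(s+t)+f(s-t)-2f(s)}{t^2}\le0
$$
at every interior point $s$. For $\epsilon>0$, no affine function added to $f(s)-\epsilon s^2$ can then produce an interior local minimum. So $f(s)-\epsilon s^2$ lies above its chords. Letting $\epsilon\to0$ shows that $f$ is concave. Continuity extends the conclusion to $\overline\Omega$. ∎

## 6. Proof of Theorem 1.1

We return to the notation of Section 2. We may assume $k\le n$.

*Proof of Proposition 2.1.* First let $\psi$ satisfy (3.1). For any choice of sites, define $h(t,p)$ by the silhouette heights $p$ and
$$
h_{x,\pm}=\ell(x)/2\pm tm(x).
$$
This map is affine. Since $K_t$ is convex, it sends the domain of $G_S$ into $\overline\Omega$. By Theorem 5.1, $Z_{\emptyset,\,n-q,\,k-q}(h(t,p))$ is log-concave in $(t,p)$.

Pointwise limits preserve log-concavity. Letting $\eta\to0$, we find that
$$
\int\Gamma_{t,p}(x_1,\dots,x_{n-q})\,d\lambda^{\otimes(n-q)}\tag{6.1}
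$$
is log-concave in $(t,p)$. Here $\Gamma_{t,p}$ is obtained by integrating the integrand of $G_S$ over the heights, with the abscissas fixed.

The function $\Gamma_{t,p}$ is bounded, and it is continuous on $(\operatorname{int}D)^{n-q}$. Indeed, the envelopes depend continuously on abscissas in $\operatorname{int}D$, and the heights for which some point lies exactly on an envelope of the others form a null set, so dominated convergence applies. Let $\lambda$ converge weakly to Lebesgue measure on $D$. Then (6.1) converges to $G_S(t,p)$, which is therefore log-concave.

Finally, for finite $v_0$ the weights $\psi(v)=\big(1+e^{s(v-v_0)-\sqrt s}\big)^{-1}$ satisfy (3.1) and converge boundedly to $\mathbf 1\{v\le v_0\}$ as $s\to\infty$. Letting $v_0\to\infty$ gives the remaining case. ∎

*Proof of Theorem 1.1.* Take $v_0=\operatorname{Vol}K-a$. By Proposition 2.1 and Prékopa's theorem, $\Psi_S$ is log-concave on $[-1,1]$. It is even, by reflection, and so it is nonincreasing on $[0,1]$. By (2.1), the left side of (1.1) does not decrease when $K$ is replaced by its Steiner symmetral.

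Some sequence of successive Steiner symmetrals of $K$ converges to a translate of $B$ in the Hausdorff metric [13, Section 10.3]. The corresponding uniform measures converge in total variation. Hence the probabilities of the event $\{N\ge k,\ \operatorname{Vol}\le v_0\}$ converge, and (1.1) follows. ∎

## 7. Proof of Theorem 1.2

Ellipsoids give equality, by affine invariance. Suppose that $K$ gives equality, and take $\psi\equiv1$.

By Theorem 1.1, no Steiner symmetrization can increase $P(N\ge k)$. So in every direction, (2.1) and the monotonicity of $\Psi_S$ give $\Psi_S(0)=\Psi_S(1)$ for almost every $S$. By dominated convergence $\Psi_S(t)$ is continuous in $S$. Therefore
$$
\Psi_S\text{ is constant on }[-1,1]\text{ for every }S.\tag{7.1}
$$

We will deduce that $m$ is affine on $\operatorname{int}K'$. This suffices, by Brunn's classical theorem that a convex body is an ellipsoid if the midpoints of each family of parallel chords lie in a hyperplane. The same theorem is used for the equality case in [7].

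*The case $d\ge3$.* Take $q=k-1$, and put $n'=n-q\ge1$. We have $c\ge1$ unless all $n'$ points lie in $P(p)$. Hence
$$
G_S(t,p)=\operatorname{Vol}\big(K_t\cap(D\times\mathbb R)\big)^{n'}-\operatorname{Vol}(P(p))^{n'},
$$
and the first term does not depend on $t$. Write $m_S=(m(s_1),\dots,m(s_q))$. By (7.1), the integral of
$$
\operatorname{Vol}(P(p+m_S))^{n'}+\operatorname{Vol}(P(p-m_S))^{n'}-2\operatorname{Vol}(P(p))^{n'}
$$
over the box $|p_r|\le\ell(s_r)/2$ is zero. The integrand is continuous, and it is nonnegative by convexity. It therefore vanishes at $p=0$, which gives $\operatorname{Vol}P(m_S)=0$. Thus $m$ agrees on $S$ with an affine function.

Given $x_0\in\operatorname{int}K'$, choose a sphere through $x_0$ inside $\operatorname{int}K'$. Choose $k-2\ge d$ further points on it which affinely span $\mathbb R^{d-1}$. Together with any $x$ near $x_0$, these points form an admissible $S$. So $m$ is affine near $x_0$, and hence on all of $\operatorname{int}K'$.

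*The case $d=2$.* Suppose that $m$ is not affine. Then some $x_0\in\operatorname{int}K'$ has no neighborhood on which $m$ is affine. Every neighborhood of $x_0$ therefore contains an interval $[s_1,s_2]$ in whose interior $m$ never meets its chord. Shearing each $K_t$, and replacing $t$ by $-t$ if necessary, we may assume that
$$
m(s_1)=m(s_2)=0,\qquad m>0\text{ on }(s_1,s_2).
$$
Put $S=(s_1,s_2)$, $n'=n-2$ and $j=k-2$, so that $2\le j\le n'$.

For each $t$, the function $G_S(t,\cdot)$ is positive and continuous on the same rectangle, and zero outside it. We use Dubuc's description of equality in the Prékopa–Leindler inequality [5]: if nonnegative functions $f_0,f_1,f_2$ have the same finite positive integral and $f_0(\frac{p+p'}2)\ge\sqrt{f_1(p)f_2(p')}$ for all $p,p'$, then $f_1$ is almost everywhere a translate of $f_0$. By Proposition 2.1 and (7.1), this applies to $G_S(0,\cdot)$ and $G_S(\pm t,\cdot)$. The supports coincide, so the translation is zero. Thus
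$$
G_S(t,p)=G_S(0,p)\quad\text{for all }t\text{ and }p.\tag{7.2}
$$

Take $p=(\ell(s_1)/2,\ell(s_2)/2)$, so that $\sigma=P(p)$ is a chord of the upper boundary of $K_0$. Let $T=K_0\cap([s_1,s_2]\times\mathbb R)$. For small $t>0$, passing from $K_0$ to $K_t$ adds a strip $T^+$ above $T$ and removes a strip $T^-$ from its bottom. Both strips have area $t\int_{s_1}^{s_2}m$. Hence
$$
G_S(t,p)-G_S(0,p)=n'\operatorname{Area}(T)^{n'-1}\Big(\int_{T^+}\varphi-\int_{T^-}\varphi\Big)+O(t^2),\tag{7.3}
$$
where $\varphi(z)$ is the probability that $z$ and $n'-1$ independent uniform points of $T$ give $c\ge j$.

Let $c_0$ be the value of $c$ for the $n'-1$ uniform points alone, and let $\varphi_0=P(c_0\ge j-1)$. Let $\epsilon$ be the probability that at least one of these points lies above $\sigma$.

If $z\in T^+$, then $z$ is a vertex, and it does not affect the points below $\sigma$. Hence $\varphi(z)\ge\varphi_0-\epsilon$.

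If $z\in T^-$, then always $c\le1+c_0$. Consider the event that the $n'-1$ points lie in the triangle $\operatorname{conv}(\sigma,z)$ and are in convex position together with the endpoints of $\sigma$. On this event $c_0=n'-1\ge j-1$, whereas $c\le1<j$. Hence
$$
\varphi(z)\le\varphi_0-\beta\Big(\frac{\operatorname{Area}\operatorname{conv}(\sigma,z)}{\operatorname{Area}T}\Big)^{n'-1},
$$
where $\beta>0$ depends only on $n'$, by affine invariance.

As the interval shrinks to $x_0$, the horizontally rescaled $T$ tends to a rectangle with top side $\sigma$. So $\epsilon\to0$, while the ratio of areas tends to $1/2$ uniformly in $z\in T^-$. For a short enough interval, the right side of (7.3) is therefore positive for all small $t>0$. This contradicts (7.2). ∎
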